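\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\mA}{\mathcal A}
\newcommand{\mB}{\mathcal B}
\newcommand{\mC}{\mathcal C}
\newcommand{\mD}{\mathcal D}
\newcommand{\mE}{\mathcal E}
\newcommand{\mF}{\mathcal F}
\newcommand{\mH}{\mathcal H}
\newcommand{\mL}{\mathcal L}
\newcommand{\mS}{\mathcal S}
\newcommand{\mT}{\mathcal T}
\newcommand{\mV}{\mathcal V}
\newcommand{\mW}{\mathcal W}
\newcommand{\mY}{\mathcal Y}
\newcommand{\mZ}{\mathcal Z}
\newcommand{\dom}{\mathsf D}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

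\title[The Kato problem without doubling]{The Kato square root problem
without doubling: mixed boundary conditions on subanalytic domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35J25, 47B44, 32B20}

\begin{document}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$ be open, let $D\subset\partial\Omega$ be closed,
possibly empty, and let $\mV$ be the closure in $H^1(\Omega;\C)$ of the
functions which vanish near $D$. Write $Su=(u,\nabla u)$. A bounded measurable
complex matrix function $A$ defines the form
\begin{equation}\label{form}
 J_A[u,v]=(ASu,Sv),\qquad u,v\in\mV,
\end{equation}
where $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $L_2$. We assume that, for some
$\kappa>0$,
\begin{equation}\label{coercive}
 \re J_A[u,u]\ge\kappa\|Su\|^2,\qquad u\in\mV.
\end{equation}
The associated maximal accretive operator $L_A$ is an elliptic operator in
divergence form, with a Dirichlet condition on $D$ and the natural condition on
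the rest of the boundary; see \cite[Chapter VI]{Kato}. One asks whether
$\dom(\sqrt{L_A})=\mV$. For mixed conditions this question goes back to
Lions \cite{Lions}.

On $\R^n$ the answer is positive by the theorem of Auscher, Hofmann, Lacey,
McIntosh and Tchamitchian \cite{AHLMT}. Pure boundary conditions on strongly
Lipschitz domains were treated in \cite{AT}. Axelsson, Keith and McIntosh
\cite{AKM} answered Lions' question when $(\Omega,D)$ is a bi-Lipschitz image of
a smooth pair. Their hypotheses were relaxed by Egert, Haller-Dintelmann and
Tolksdorf \cite{EHT}, and then by Bechtel, Egert and Haller-Dintelmann
\cite{BEH}, who need $D$ to be Ahlfors--David regular and $\Omega$ to be locally
uniform near $\partial\Omega\setminus D$. Robin conditions on locally uniform
domains are treated in \cite{BR}. (A result for arbitrary domains was announced
in the preprint \cite{Pre}. The later paper \cite{BEH} records the general
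problem as open, and we make no use of \cite{Pre}.)

In \cite{AT,AKM,EHT,BEH,BR} the functions in $\mV$ extend to $H^1(\R^n)$, and
the proofs rest on harmonic analysis for a doubling measure. The following
theorem needs neither of these. Recall that a set is \emph{globally subanalytic}
if its image under $x\mapsto(x_j(1+x_j^2)^{-1/2})_j$ is subanalytic, and that a
function is so if its graph is. Examples are all semialgebraic sets, and all
bounded sets described near each point of their closure by finitely many real
analytic inequalities.

\begin{thm}\label{main}
Suppose that $\Omega$ is, up to a null set, the union of open subsets
$\Omega_1,\dots,\Omega_p$, where $\Omega_i$ is a bi-Lipschitz image of an open
set $G_i\subset\R^n$ which is convex or globally subanalytic. Let $D$ be any
closed subset of $\partial\Omega$, and assume \eqref{coercive}. Then
$\dom(\sqrt{L_A})=\mV$, and
\[
 \|\sqrt{L_A}u\|\approx\|\nabla u\|+\|u\|,\qquad u\in\mV.
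\]
The constants depend only on $n$, $p$, $\kappa$, $\|A\|_\infty$, the
bi-Lipschitz constants, and those $G_i$ which are not convex. A semialgebraic
$G_i$ enters only through the number and the degrees of the polynomials
defining it.
\end{thm}

The domains of \cite{AKM} are of this type. Nothing is assumed about the way the
pieces meet, about their thickness, or about the order of their cusps. Thus one
constant serves for all unions of $p$ convex open sets, and one for all sets
$\{P>0\}$ with $P$ a polynomial of given degree.

A simple example shows what such domains may look like. Attach a thin fin to a
half ball:
\[
 \Omega=\{x\in\R^3:|x|<1,\ x_2<0\}\cup
 \{x\in\R^3:|x_2|<x_1<\tfrac12,\ |x_3|<x_1^3\}.
\]
If $B$ is the ball with centre $(r,r/2,0)$ and small radius $r$, then
$|\Omega\cap B|\approx r^3$ and $|\Omega\cap\frac14B|\approx r^5$. So Lebesgue
measure on $\Omega$ is not doubling, for the Euclidean or for the inner
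distance. Bump functions supported in $\frac14B$ show that
$H^1(\Omega)\not\subset L_6(\Omega)$, and that the averaged Sobolev inequality
on balls fails for every exponent $q>2$.

We deduce Theorem \ref{main} from Theorem \ref{systems}, which concerns weighted
systems with local boundary conditions. It says that the square root estimate
follows from a Poincar\'e inequality on cubes in which the constants are
replaced by any space of bounded dimension. No condition on volume growth is
imposed. Theorem \ref{systems} also contains the square root theorem of
\cite{BEH}, without the regularity of $D$, and it allows log-concave and
subanalytic weights. Our conditions are sufficient only. We do not characterise
the open sets on which the estimate holds.

The proof uses no Carleson measures, maximal functions or $T(b)$ argument. Their
place is taken by Theorem \ref{tree}, on vectors in a Hilbert space indexed by a
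tree, which we apply twice. The first application turns the Poincar\'e
inequality into a square sum estimate of the kind that Dorronsoro \cite{Dor}
proved for affine approximation on $\R^n$. The second is to the differences of
Galerkin projections on nested cubes. These resemble the adapted martingale
differences of Coifman, Jones and Semmes \cite{CJS}. That finite dimension can
replace doubling is suggested by the matrix Carleson embedding theorem of Culiuc
and Treil \cite{CT}.

\section{Square sum estimates on trees}\label{statement}

A finite partially ordered set $\mF$ is a \emph{forest} if $\{R:R\ge Q\}$ is
totally ordered for each $Q\in\mF$. The least $R>Q$, if there is one, is the
\emph{parent} $\hat Q$ of $Q$, and $Q$ is a \emph{child} of $\hat Q$. A set
$\mD\subset\mF$ is a \emph{lower set} if $R\le Q\in\mD$ implies $R\in\mD$.

Let $(f_Q)_{Q\in\mF}$ be vectors in a Hilbert space $\mH$, and let $P_Q$ be the
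orthogonal projection onto the span of $\{f_R:R\le Q\}$. For $\mT\subset\mF$ put
\[
 \omega_Q=\|f_Q\|^2,\quad \omega(\mT)=\sum_{Q\in\mT}\omega_Q,\quad
 f_\mT=\sum_{Q\in\mT}f_Q,\quad x_Q^\mT=P_Q\sum_{R\in\mT,\,R>Q}f_R.
\]
We make three hypotheses, with constants $C_0\ge2$ and $N\ge1$.
\begin{itemize}
\item[(H1)] (Locality) If $Q$ and $R$ are incomparable, then $f_Q\perp f_R$.
\item[(H2)] (Partial sums) For all lower sets $\mD$ and scalars $\lambda_Q$,
\[
 \Big\|\sum_{Q\in\mD}\lambda_Qf_Q\Big\|\le
 C_0\Big\|\sum_{Q\in\mF}\lambda_Qf_Q\Big\|.
\]
\item[(H3)] (Finite rank) There are subspaces $F_Q\subset\mH$ of dimension at
most $N$ such that, for all $\mT\subset\mF$,
\[
 \sum_{Q\in\mT}\dist(x_Q^\mT,F_Q)^2\le C_0\big(\omega(\mT)+\|f_\mT\|^2\big).
\]
\end{itemize}
Throughout, the constants in $\lesssim$ and $\approx$ depend only on those in
the hypotheses in force. They never depend on $\mF$.

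\begin{thm}\label{tree}
Under {\rm(H1--3)} we have
$\sum_{Q\in\mF}\|f_Q\|^2\le C\|\sum_{Q\in\mF}f_Q\|^2$, where $C$ depends only on
$C_0$ and $N$.
\end{thm}

The proof occupies Section \ref{proof}.

\subsection{Central cubes}

Our forests will consist of cubes, ordered by inclusion. Cubes are open and
parallel to the axes, $\ell(Q)$ is the side length of $Q$, and $\lambda Q$ is
its concentric dilate. We write $\|\cdot\|_G$ and $\dist_G$ for the $L_2$ norm
and distance after restriction to a set $G$, and $|c|$ for the $\ell_2$ norm of
a sequence.

Let $\triangle_k$ be the grid of cubes $3^{-k}(z+(0,1)^n)$, $z\in\Z^n$. For
$a\in\{0,\frac18,\dots,\frac78\}^n$ and $k\ge1$, put
\[
 \mC^a_k=\{Q:3Q\in a+\triangle_{k-1}\},\qquad
 \mC^a=\bigcup_{k\ge1}\mC_k^a,\qquad \mC_k=\bigcup_a\mC_k^a.
\]
Then $\mC_k^a\subset a+\triangle_k$, and the following facts hold.
\begin{itemize}
\item Two cubes of $\mC^a$ are nested or disjoint. The cubes $3Q$,
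$Q\in\mC^a_k$, are disjoint. If $Q,R\in\mC^a$, $\ell(R)>\ell(Q)$ and $R$ meets
$3Q$, then $R\supset3Q$.
\item Since $3$ and $8$ are coprime, the centres of the cubes in $\mC_k$ form a
translate of $\frac38 3^{-k}\Z^n$. Hence there is a partition of unity
$0\le\chi_Q\in C_0^\infty(\frac12Q)$, $Q\in\mC_k$, with
$|\nabla\chi_Q|\lesssim3^k$.
\end{itemize}

The first use of Theorem \ref{tree} is a bound for triangular truncation.

\begin{cor}\label{triangle}
Let $\mF\subset\mC^a$ be finite, and let $b_Q$, $\phi_Q$ be elements of an $L_2$
space of vector valued functions which vanish outside $Q$. Suppose that there
are spaces $E_Q$ of dimension at most $N$ such that, for all sequences $c$,
\begin{gather*}
 \Big\|\sum c_Qb_Q\Big\|\lesssim|c|,\qquad
 \Big\|\sum c_Q\phi_Q\Big\|\le B|c|,\\
 \sum_Q\dist_Q\Big(\sum_{R\supsetneq Q}c_Rb_R,E_Q\Big)^2\lesssim|c|^2.
\end{gather*}
Then the matrix $T$ with entries $T_{RQ}=(b_Q,\phi_R)$ for $R\subsetneq Q$, and
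$T_{RQ}=0$ otherwise, has norm $\lesssim B$ on $\ell_2(\mF)$.
\end{cor}

\begin{proof}
We may take $B=1$. Let $(e_Q)$ be the standard basis, fix $c$, and define
\[
 f_Q=\big(c_Qe_Q,\ c_QTe_Q-(Tc)_Qe_Q\big)\in\ell_2(\mF;\C^2).
\]
Then $\sum f_Q=(c,0)$ and $\|f_Q\|^2\ge|c_Q|^2+|(Tc)_Q|^2$, so it is enough to
check (H1--3). The vector $f_Q$ is supported in $\{R:R\subset Q\}$, which gives
(H1). If $\mD$ is a lower set, then
\[
 \sum_{Q\in\mD}\lambda_Qf_Q=1_\mD\sum_{Q\in\mF}\lambda_Qf_Q
 -\Big(0,\ \sum_{R\in\mD}\Big(\sum_{Q\notin\mD}\lambda_Qc_Qb_Q,\phi_R\Big)e_R\Big),
\]
because a cube $R\in\mD$ is either strictly contained in $Q\notin\mD$ or
disjoint from it. The last term has norm
$\lesssim|\lambda c|\le\|\sum\lambda_Qf_Q\|$. This is (H2). Finally,
\[
 x_Q^\mT=P_Q\Big(0,\sum_{R\subset Q}(g,\phi_R)e_R\Big),\qquad
 g=1_Q\sum_{R\in\mT,\,R\supsetneq Q}c_Rb_R.
\]
Thus $x_Q^\mT$ is the image of $g$ under a linear contraction independent of
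$\mT$. Take for $F_Q$ the image of $1_QE_Q$, and apply the last assumption to
$1_\mT c$ to obtain (H3).
\end{proof}

\section{Square roots of weighted systems}\label{roots}

We now state the general result, derive Theorem \ref{main} from it, and then
prove it by means of Theorem \ref{tree}.

{\bf Assumptions on $\Omega$, $\mu$ and $\mV$.}
Let $\Omega\subset\R^n$ be open, and let $\mu>0$ be a measurable function such
that $\mu$ and $1/\mu$ are locally bounded in $\Omega$. From now on $L_2$ norms
are taken over $\Omega$ with respect to $\mu\,dx$. Let $H^1(\Omega,\mu;\C^m)$ be
the Hilbert space of locally $H^1$ functions with finite norm $\|Su\|$. A
\emph{local space} is a closed subspace $\mV$ of it which contains
$C_0^\infty(\Omega;\C^m)$ and is invariant under multiplication by compactly
supported Lipschitz functions on $\R^n$. The space in the introduction is local,
as are the form domains in \cite{AKM,BEH}.

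{\bf Assumptions on $A$.}
The function $A$ is bounded and measurable, its values are complex square
matrices of size $m+nm$, and the form \eqref{form} satisfies \eqref{coercive}.
We abbreviate $J=J_A$, and $L=L_A$ is the associated operator in
$L_2(\Omega,\mu;\C^m)$.

For a cube $Q$ with centre $z$ and side $\ell$, let
\[
 \varphi_Q(x)=\prod_{j=1}^n\big(1-4\ell^{-2}(x_j-z_j)^2\big)_+^2.
\]

\begin{defn}
A local space $\mV$ has \emph{property} (P) if there are $N$ and $C$ such that,
for each cube $Q$ with $\ell(Q)\le1$, some subspace
$K_Q\subset L_2(\Omega\cap Q,\mu;\C^m)$ of dimension at most $N$ satisfies
\[
 \dist(\varphi_Qu,K_Q)\le C\ell(Q)\|\varphi_QSu\|,\qquad u\in\mV.
\]
\end{defn}

When $K_Q=\varphi_Q\C^m$, this is the usual Poincar\'e inequality with a
cut-off, in inhomogeneous form.

\begin{defn}
Let $\mV_i$, $1\le i\le p$, be local spaces on open sets $G_i\subset\R^{n_i}$
with weights $\mu_i$. We say that $\mV$ is \emph{assembled} from them if there
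are measurable sets $\Omega_i\subset\Omega$ and Lipschitz maps
$\pi_i:\Omega_i\to G_i$ such that
$\|g\circ\pi_i\|_{\Omega_i}\le C\|g\|_{L_2(G_i,\mu_i)}$ for all Borel functions
$g$, and every $u\in\mV$ can be written
\[
 u=\sum_{i=1}^p1_{\Omega_i}\,u_i\circ\pi_i,\qquad u_i\in\mV_i,\quad
 \|Su_i\|_{L_2(G_i,\mu_i)}\le C\|Su\|.
\]
\end{defn}

\begin{thm}\label{systems}
Let $\mV$ be a local space which has property {\rm(P)}, or is assembled from
local spaces with property {\rm(P)}. Then $\dom(\sqrt L)=\mV$ and
$\|\sqrt Lu\|\approx\|Su\|$ for $u\in\mV$. The constants depend only on the
dimensions, $\kappa$, $\|A\|_\infty$ and the constants in the two definitions.
\end{thm}

Our examples come from the next result.

\begin{prop}\label{examples}
The space $H^1(\Omega,\mu;\C^m)$ has property {\rm(P)} in each of these cases.
\begin{itemize}
\item[(i)] $\Omega$ is convex and $\log\mu$ is concave. The constants depend
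only on $n$ and $m$.
\item[(ii)] $\Omega$ is globally subanalytic, and $\mu=g^s$ with $g>0$ globally
subanalytic and $s\in\R$. For fixed $s$, the constants are uniform as
$(\Omega,g)$ varies in a globally subanalytic family.
\end{itemize}
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\pi_i:\Omega_i\to G_i$ be the bi-Lipschitz maps and put
$u_i=u\circ\pi_i^{-1}$. After replacing the $\Omega_i$ by disjoint measurable
subsets with the same union, we see that $\mV$ is assembled from the unweighted
spaces $H^1(G_i;\C)$. Apply Proposition \ref{examples} and Theorem
\ref{systems}. For the last assertion, take the coefficients of the polynomials
as parameters. The sets in question then belong to finitely many semialgebraic
families.
\end{proof}

\begin{rem}
(a) Let $\mu=1$. If there is a bounded extension operator
$\mV\to H^1(\R^n;\C^m)$, then $\mV$ is assembled from $H^1(\R^n;\C^m)$. Such an
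operator exists for the form domain of \cite{BEH} whenever $\Omega$ is locally
uniform near $\partial\Omega\setminus D$, for any closed $D$
\cite[Section 2.2]{BEH}.

(b) Property (P) passes to local subspaces. So all the weights in Proposition
\ref{examples} are allowed, with any local boundary condition. They need not be
doubling. For $A_2$ weights on $\R^n$ the square root estimate is due to
Cruz-Uribe and Rios \cite{CR}.

(c) Cusps of infinite order are covered too. Let $\mu=1$ and
$\Omega=\{(x,y)\in\R^d\times\R^{n-d}:|y|<h(x)\}$, where $h\ge0$ is Lipschitz and
log-concave on $\R^d$, for instance $h(x)=e^{-1/x}1_{x>0}$. The mean $u_1(x)$ of
$u(x,h(x)z)$ over $|z|<1$ belongs to $H^1(\{h>0\},h^{n-d})$. Poincar\'e's
inequality in the cross sections gives $\|(u-u_1)/h\|\lesssim\|\nabla u\|$.
Therefore $u-u_1$ extends boundedly to $H^1(\R^n)$, by reflection in $|y|=h(x)$
and a cut-off in $|y|/h(x)$. So every local space on $\Omega$ is assembled from
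two spaces of type (i).
\end{rem}

The proof of Theorem \ref{systems} passes through an intermediate property.

\begin{defn}
A local space $\mV$ has \emph{property} (D) if there are spaces
$\mE_k=\bigoplus_{G\in\triangle_k}E_G$, with
$E_G\subset L_2(\Omega\cap G,\mu;\C^m)$ of dimension at most $N$, such that
\[
 \sum_{k\ge1}9^k\dist(u,\mE_k)^2\le C\|Su\|^2,\qquad u\in\mV.
\]
\end{defn}

\begin{prop}\label{PD}
Property {\rm(P)} implies property {\rm(D)}.
\end{prop}

\begin{prop}\label{DK}
If $\mV$ has property {\rm(D)}, then
\begin{equation}\label{quadratic}
 \int_0^\infty\|tL(I+t^2L)^{-1}u\|^2\,\frac{dt}t\lesssim\|Su\|^2,\qquad u\in\mV.
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{systems}]
Suppose that $\mV$ is assembled from spaces $\mV_i$ with property (D), and let
$\mE^i_k$ be their approximating spaces. For $G\in\triangle_k$, let $E_G$ be
spanned by the functions $1_{G\cap\Omega_i}\,g\circ\pi_i$ with $g\in\mE_k^i$.
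Its dimension is bounded, because $\pi_i(G\cap\Omega_i)$ meets boundedly many
grid cubes of side $3^{-k}$. Also
$\dist(u,\mE_k)\lesssim\sum_i\dist(u_i,\mE_k^i)$. In view of Proposition
\ref{PD}, the space $\mV$ in the theorem therefore has property (D).

As $L$ is injective and maximal accretive, the integral in \eqref{quadratic} is
comparable to $\|\sqrt Lu\|^2$ for $u\in\dom(L)$ \cite{Mc,ADM}. Since $\dom(L)$
is dense in $\mV$, Proposition \ref{DK} gives $\mV\subset\dom(\sqrt L)$ and
$\|\sqrt Lu\|\lesssim\|Su\|$. The same holds for $L^*$. The usual duality
argument then gives, for $u\in\dom(L)$,
\[
 \kappa\|Su\|^2\le|(\sqrt Lu,\sqrt{L^*}u)|\lesssim\|\sqrt Lu\|\,\|Su\|.
\]
This proves the theorem, because $\dom(L)$ is a core for $\sqrt L$.
\end{proof}

It remains to prove the three propositions.

\subsection{Poincar\'e inequalities on subanalytic sets}

A Poincar\'e inequality on a fixed bounded subanalytic domain was proved by
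A.~and G.~Valette \cite{VV}. We need constants which are uniform in families,
and for this we cut the sets into pieces. Two known results are used.

The first is the inequality of Brascamp and Lieb \cite{BL}; see \cite{BoL} for
convex domains. Let $P\subset\R^n$ be open and convex, let $V\in C^2(P)$ have
positive definite Hessian $V''$, and let $d\nu=e^{-V}g\,dy$ with $g>0$
log-concave. Then, for locally $H^1$ functions $u$,
\begin{equation}\label{BLineq}
 \inf_c\int_P|u-c|^2\,d\nu\le\int_P\langle(V'')^{-1}\nabla u,\nabla u\rangle\,d\nu.
\end{equation}
This form follows from the one for smooth data and finite $\nu$ by mollifying
$u$ and $\log g$ on relatively compact convex subsets which exhaust $P$.

The second is the preparation theorem of Parusi\'nski and Lion--Rolin
\cite{Par,LR}; see also \cite{Mil}. Let $X\subset\R^d\times[-1,1]$ be globally
subanalytic, and let finitely many globally subanalytic real functions on $X$ be
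given. Then $X$ is a finite disjoint union of graphs over subsets of $\R^d$ and
of bands
\[
 \{(t,\theta(t)\pm z):t\in B,\ a(t)<z<b(t)\},\qquad 0\le a<b,
\]
each with a fixed sign, on which each given function has the form
\begin{equation}\label{prep}
 c_0(t)z^{r_0}\,U\big(c_1(t)z^{r_1},\dots,c_s(t)z^{r_s}\big).
\end{equation}
Here $B,\theta,a,b,c_j$ are globally subanalytic, the $r_j$ are rational, the
arguments of $U$ are bounded on the band, and $U$ is positive and analytic near
the closure of their range.

We iterate this to obtain charts which are convex in logarithmic coordinates.
They are close to the charts by bounded monomials in \cite{CPW}. On an open
convex set $P$, a \emph{monomial} is the exponential of a real affine function.
Call $h\in C^1(P)$ \emph{mild}, with constant $K$, if $|h|\le K$ and there are at
most $K$ monomials $M_l\le1$ on $P$ such that
\[
 |\partial_\xi h|\le K\sum_l|\partial_\xi M_l|\qquad\text{for all }\xi\in\R^n.
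\]
Call a function \emph{prepared} if it is zero, or equals $\pm Me^h$ with $M$ a
monomial and $h$ mild. The following rules are immediate, with control of the
constants. Products of prepared functions, and real powers of positive ones, are
prepared. A bounded prepared function is mild. A $C^1$ function of mild
functions is mild, if it and its gradient are bounded on their range.

\begin{lem}\label{charts}
Let $X\subset\R^d\times[-1,1]^n$ and $g_1,\dots,g_r:X\to\R$ be globally
subanalytic. There is $K$ such that each fibre $X_t$ is, up to a null set, the
disjoint union of at most $K$ open subsets $\Phi(P)$, where $P\subset\R^n$ is
open and convex, $\Phi$ is a $C^1$ diffeomorphism, and $\det\Phi'$ and all
$g_j(t,\Phi(\cdot))$ are prepared with constant $K$.
\end{lem}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Prepare the $g_j$ in the
last variable. The graphs have null fibres, so consider a band. Apply the
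inductive hypothesis to its base and to the functions $\theta$, $a$, $b$, $b-a$
and all the coefficients $c_j$. Fix $t$ and one of the resulting charts
$\Phi_0:P_0\to B_t$, and regard these functions as defined on $P_0$.

Choose monomials $\alpha$, $\beta$ with $2a\le\alpha\lesssim a$ and
$b\lesssim\beta\le b/2$, taking $\alpha=0$ if $a=0$. Then $\alpha-a$ and
$b-\beta$ are prepared. Over the convex set $\{\alpha<\beta\}$, cut the interval
$a<z<b$ at $\alpha$ and $\beta$. Over the interior of the convex set
$\{\alpha\ge\beta\}$, where $b\lesssim a$, leave it uncut.

On the piece $\alpha<z<\beta$ put $z=e^{y_n}$. The new domain is convex. Every
other non-empty piece has the form $a_1<z<b_1$, where $a_1$ and $b_1-a_1$ are
prepared and $b_1\lesssim a_1$. There put
\[
 z=a_1+(b_1-a_1)e^{y_n}=a_1\Big(1+\frac{b_1-a_1}{a_1}e^{y_n}\Big),\qquad y_n<0.
\]
In both cases $z$ and $\partial z/\partial y_n$ are prepared. Hence
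$\Phi=(\Phi_0,\theta\pm z)$ has prepared Jacobian. The arguments of $U$ in
\eqref{prep} are bounded and prepared, so $\log U$ is mild. Thus the $g_j$ are
prepared. None of the constants depends on $t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{examples}]
Rescale $Q$ to the unit cube centred at $0$. It suffices to split
$\Omega\cap Q$, up to a null set, into boundedly many open sets $Y$ on which
\begin{equation}\label{piece}
 \inf_c\int_Y|u-c|^2\varphi_Q^2\mu\,dx\lesssim\int_Y|\nabla u|^2\varphi_Q^2\mu\,dx.
\end{equation}
Indeed, $K_Q$ can then be taken as the sum of those spaces $1_Y\varphi_Q\C^m$
which lie in $L_2$; on the other pieces the constant $c$ must be zero.

In case (i) no splitting is needed. Use \eqref{BLineq} with $V=|x|^2$ and
$g=\varphi_Q^2\mu$.

In case (ii), include the centre and the side of $Q$ among the parameters. Apply
Lemma \ref{charts} to the rescaled sets $\Omega\cap Q$ and to the functions
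$\varphi_Q$, $g$, $x_1,\dots,x_n$. Let $Y=\Phi(P)$. The pullback of
$\varphi_Q^2\mu\,dx$ is comparable to $M\,dy$ for a monomial $M$. The components
of $\Phi$ are bounded and prepared, and so mild. Hence there are boundedly many
monomials $M_l\le1$ such that
\[
 |\Phi'\xi|^2\lesssim4\sum_l|\partial_\xi M_l|^2=\langle V''\xi,\xi\rangle,
 \qquad V=\sum_lM_l^2.
\]
In particular $V''>0$, and
$\langle(V'')^{-1}\nabla(u\circ\Phi),\nabla(u\circ\Phi)\rangle
\lesssim|\nabla u|^2\circ\Phi$. Since $V$ is bounded, \eqref{BLineq} for
$d\nu=e^{-V}M\,dy$ gives \eqref{piece}.
\end{proof}

\subsection{From the Poincar\'e inequality to a square sum}

\begin{proof}[Proof of Proposition \ref{PD}]
\emph{Test functions.} Let $Q\in\mC^a$, and write $\ell=\ell(Q)$,
$\varphi=\varphi_Q$ and $\psi=\varphi^2$. Then
\begin{equation}\label{psi}
 \psi+\ell|\nabla\psi|+\ell^2|\nabla^2\psi|\lesssim\varphi.
\end{equation}
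By (P) for $3Q$, the space $K'_Q=1_Q\varphi_{3Q}^{-1}K_{3Q}$ satisfies
\begin{equation}\label{weakP}
 \dist_Q(g,K_Q')\lesssim\ell\|Sg\|_{3Q},\qquad g\in\mV.
\end{equation}

Complete the restrictions of $\mV$ to $\Omega\cap Q$ in the norm
$\|\varphi Sw\|$. The completion consists of locally $H^1$ functions, and the
inequality in (P) extends to it. By \eqref{psi}, multiplication by $\psi$ or by
$\partial_j\psi$ maps it into $\mV$.

Let $\theta\in L_2(\Omega\cap Q,\mu;\C^m)$ be orthogonal to $K_Q$. By (P) and
the Riesz representation theorem, there is a unique $w$ in the completion with
\[
 (\varphi Su,\varphi Sw)=\ell^{-1}(\varphi u,\theta)\quad\text{for all }u\in\mV,
 \qquad \|\varphi Sw\|\lesssim\|\theta\|.
\]
Call $\theta$ \emph{admissible} if in addition $\varphi w\perp K_Q$ and
$w\,\partial_j\psi\perp K_Q'$ for $j=1,\dots,n$. The admissible functions form
the orthogonal complement of a space $Z_Q$ of dimension at most $(n+2)N$. We
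shall prove that
\begin{equation}\label{Zsum}
 \sum_{Q\in\mC^a}\ell(Q)^{-2}\dist(\varphi_Qu,Z_Q)^2\lesssim\|Su\|^2.
\end{equation}
This gives (D). To see it, partition each $G\in\triangle_k$ into boundedly many
Borel sets, each inside some $\frac12Q$ with $Q\in\mC_k$. Let $E_G$ be the sum
of the restrictions of the spaces $\varphi_Q^{-1}Z_Q$ to these sets.

Let $\mF\subset\mC^a$ be finite. For each $Q\in\mF$ choose an admissible
$\theta_Q$ with $\|\theta_Q\|\le1$, and put
\[
 v_Q=\psi w,\qquad b_Q^j=w\,\partial_j\psi,\qquad b_Q=(0,b_Q^1,\dots,b_Q^n).
\]
These functions vanish outside $Q$. Since $Sv_Q=\psi Sw+b_Q$,
\begin{equation}\label{identity}
 \ell^{-1}(\varphi_Qu,\theta_Q)=(Su,Sv_Q)-(Su,b_Q),\qquad u\in\mV.
\end{equation}
Admissibility and (P) give $\|\varphi w\|\lesssim\ell$. By \eqref{psi} and
\eqref{weakP} it follows that
\begin{gather}
 \ell^{-1}\|v_Q\|+\|Sv_Q\|+\|b_Q^j\|+\ell\|Sb_Q^j\|\lesssim1,\label{sizes}\\
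 |(g,b_Q^j)|\lesssim\ell\|Sg\|_{3Q},\qquad g\in\mV.\label{cancel}
\end{gather}
By \eqref{identity} and duality, \eqref{Zsum} will follow from the two bounds
\[
 \Big\|\sum c_Qb_Q\Big\|\lesssim|c|,\qquad \Big\|\sum c_QSv_Q\Big\|\lesssim|c|.
\]

\emph{The first bound.} Let $c_k$ be the restriction of $c$ to cubes of side
$3^{-k}$, and let $b_k$, $b_k^j$, $v_k$ be the corresponding partial sums of
$\sum c_Qb_Q$, $\sum c_Qb_Q^j$, $\sum c_Qv_Q$. By \eqref{sizes} we have
$\|b_k\|\lesssim|c_k|$ and $\|Sb_k^j\|\lesssim3^k|c_k|$. Hence \eqref{cancel}
gives $|(b_i,b_k)|\lesssim3^{i-k}|c_i||c_k|$ for $i<k$, and the first bound
follows.

If $\ell(Q)=3^{-k}$, then $\sum_{R\supsetneq Q}c_Rb_R=\sum_{i<k}b_i$ on $Q$. So
\eqref{weakP} also gives, with $E_Q=\{0\}\times(K_Q')^n$,
\[
 \sum_Q\dist_Q\Big(\sum_{R\supsetneq Q}c_Rb_R,E_Q\Big)^2
 \lesssim\sum_k\Big(\sum_{i<k}3^{i-k}|c_i|\Big)^2\lesssim|c|^2.
\]

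\emph{The second bound.} Let $B$ be its best constant, which is finite because
$\mF$ is finite. We have just verified the hypotheses of Corollary
\ref{triangle} with $\phi_Q=Sv_Q$. For $i<k$, apply \eqref{identity} with
$u=v_k$ to the cubes of side $3^{-i}$. This gives
\[
 |(Sv_k,Sv_i)-(Sv_k,b_i)|\le3^i\|v_k\||c_i|\lesssim3^{i-k}|c_i||c_k|.
\]
Consequently
\[
 \Big\|\sum_kSv_k\Big\|^2\lesssim|c|^2+
 \Big|\sum_{R\subsetneq Q}c_Q\overline{c_R}\,(b_Q,Sv_R)\Big|
 \lesssim(1+B)|c|^2.
\]
Thus $B^2\lesssim1+B$, and $B\lesssim1$.
\end{proof}

\subsection{The quadratic estimate}

For an open set $G\subset\R^n$, let $\mV_G$ be the closed subspace of functions
in $\mV$ which vanish almost everywhere outside $G$. Their gradients vanish
there too. Put
\begin{gather*}
 \|v\|_\ell^2=\|Sv\|^2+\ell^{-2}\|v\|^2,\\
 r_\ell(u,G)=\sup\{|J[u,v]|:v\in\mV_G,\ \|v\|_\ell\le1\}.
\end{gather*}
The seminorm $r_\ell(u,G)$ measures how far $u$ is from being a solution in $G$.
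It depends only on $u|_G$, and $r_\ell(u,G)\lesssim\|Su\|_G$.

If $\chi\in C_0^\infty(G)$, $0\le\chi\le1$ and $|\nabla\chi|\lesssim1/\ell$, then
we have Caccioppoli's inequality
\begin{equation}\label{Cacc}
 \|S(\chi u)\|\lesssim\ell^{-1}\|u\|_G+r_\ell(u,G),\qquad u\in\mV.
\end{equation}
It follows from \eqref{coercive} and the identity
\[
 J[\chi u,\chi u]=J[u,\chi^2u]+(Aq,S(\chi u))-(A(S(\chi u)-q),q),
\]
where $q=S(\chi u)-\chi Su$ has norm $\lesssim\ell^{-1}\|u\|_G$.

Fix a finite family $\mF\subset\mC^a$. The inequality
$\|v\|\lesssim\ell(Q)\|Sv\|$ can fail on $\mV_Q$, for example when $Q$ contains a
room with a narrow door. We therefore construct nested subspaces
$\mW_Q\subset\mV_Q$ on which it holds, starting with the smallest cubes.

Let $\mW_Q^-$ be the sum of the spaces $\mW_R$ over the children $R$ of $Q$. On
its orthogonal complement in $\mV_Q$, the $L_2$ inner product is represented by a
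bounded self-adjoint operator. Splitting its spectrum at $\ell(Q)^2$ gives an
orthogonal decomposition $\mV_Q=\mW_Q^-\oplus\mY_Q\oplus\mZ_Q$ in $\mV$, with
\[
 \|v\|\le\ell(Q)\|Sv\|\ \text{ on }\mY_Q,\qquad
 \|v\|\ge\ell(Q)\|Sv\|\ \text{ on }\mZ_Q.
\]
The spaces $\mY_Q$ and $\mZ_Q$ are orthogonal in $L_2$ as well. Define
$\mW_Q=\mW_Q^-\oplus\mY_Q$. Since children are disjoint and at least three times
smaller, induction gives
\begin{equation}\label{Fried}
 \|v\|\le2\ell(Q)\|Sv\|,\qquad v\in\mW_Q.
\end{equation}
The next lemma shows that little is lost by testing the equation on $\mW_Q$
only.

\begin{lem}\label{defect}
Let $z_R\in\mV$, $R\in\mF$, satisfy $J[z_R,v]=0$ for all $v\in\mW_R$. Then
\[
 \sum_{Q\in\mF}r_{\ell(Q)}\Big(\sum_{R\supsetneq Q}z_R,\,3Q\Big)^2
 \lesssim\sum_{R\in\mF}\|Sz_R\|_R^2.
\]
\end{lem}

\begin{proof}
Fix $R\in\mF$ of side $3^{-j}$, and let $\ell=3^{-k}$ with $k>j$. Let
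$v=\sum v_Q$ with $v_Q\in\mV_{3Q}$, the sum being over the cubes $Q\in\mF$ of
side $\ell$ inside $R$. For $j\le i\le k$, let $e_i$ be the component of $v$
orthogonal in $\mV$ to all $\mW_Q$ with $\ell(Q)\le3^{-i}$. By \eqref{Fried},
$\|e_k\|\lesssim\ell\|v\|_\ell$.

Let $j\le i<k$. Both $v$ and $v-e_{i+1}$ are finite sums of elements of the
spaces $\mV_G$, $G\in a+\triangle_i$. If $G\in\mF$, then $1_Ge_{i+1}$ lies in
$\mY_G\oplus\mZ_G$, and $1_Ge_i$ is its component in $\mZ_G$. On the other cubes
$e_i=e_{i+1}$. Hence $\|e_i\|\le\|e_{i+1}\|$. Finally $e_j\in\mZ_R$ and
$v-e_j\in\mW_R$, so that
\[
 |J[z_R,v]|=|J[z_R,e_j]|\lesssim\|Sz_R\|_R\,3^j\|e_j\|
 \lesssim3^{j-k}\|Sz_R\|_R\|v\|_\ell.
\]
The cubes $3Q$ are disjoint, so by duality
$\sum_Qr_\ell(z_R,3Q)^2\lesssim9^{j-k}\|Sz_R\|_R^2$. The lemma follows by the
Cauchy--Schwarz inequality with weights $\ell(Q)/\ell(R)$.
\end{proof}

For a cube $Q$ of side $\ell$, define
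\[
 \beta_Q(u)=\min_{w\in\mV_Q}\big(\ell^{-1}\|w\|+r_\ell(u-w,Q)\big).
\]
The minimum exists by convexity, because \eqref{coercive} gives
\begin{equation}\label{wbound}
 \|w\|_\ell\lesssim\ell^{-1}\|w\|+r_\ell(u-w,Q)+\|Su\|_Q,\qquad w\in\mV_Q.
\end{equation}

\begin{lem}\label{beta}
If $\mV$ has property {\rm(D)}, then
$\sum_{Q\in\mC^a}\beta_Q(u)^2\lesssim\|Su\|^2$ for $u\in\mV$.
\end{lem}

\begin{proof}
It is enough to sum over a finite family $\mF$. By the Lax--Milgram lemma there
is a unique $\Pi_Qu\in\mW_Q$ with $J[u-\Pi_Qu,v]=0$ for $v\in\mW_Q$, and
$\|S\Pi_Qu\|\lesssim\|Su\|_Q$. Put
\[
 u_Q=\Pi_Qu-\sum_{\hat R=Q}\Pi_Ru\in\mW_Q,\qquad f_Q=Su_Q.
\]
Then $J[u_Q,v]=0$ whenever $v\in\mW_R$ and $R\subsetneq Q$. We check (H1--3).

Hypothesis (H1) holds by disjointness of supports. If $\mD$ is a lower set, and
$v=\sum_{\mD}\lambda_Qu_Q$ and $v'=\sum_{\mF}\lambda_Qu_Q$, then
$J[v,v]=J[v',v]$. So (H2) follows from \eqref{coercive}.

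We turn to (H3). If $Q$ has no parent, then $x_Q^\mT=0$. Otherwise let
$\ell=\ell(Q)=3^{-k}$, and let $E_Q$ be the restriction of
$\mE_k+\C u_{\hat Q}$ to $3Q$. It has bounded dimension. Give $\mV_{3Q}$ the
norm $\|\cdot\|_\ell$. By \eqref{Cacc}, the linear map
\[
 \big(\ell^{-1}U|_{3Q},\ J[U,\cdot\,]\big)\longmapsto P_QSU,\qquad U\in\mV,
\]
is well defined, with norm $\lesssim1$, on a subspace of the Hilbert space
$L_2(3Q)\oplus\mV_{3Q}^*$. Extend it with the same norm to the whole space, and
let $F_Q$ be the image of $E_Q\oplus\{0\}$. Then
\begin{equation}\label{rank}
 \dist(P_QSU,F_Q)\lesssim\ell^{-1}\dist_{3Q}(U,E_Q)+r_\ell(U,3Q),\qquad U\in\mV.
\end{equation}

Given $\mT\subset\mF$, let $z_R=u_{\hat R}$ if $R$ has a parent in $\mT$, and
$z_R=0$ otherwise. Then $\sum_R\|Sz_R\|_R^2\le\omega(\mT)$, and
\[
 x_Q^\mT=P_QSz_Q+P_QSU_Q,\qquad U_Q=\sum_{R\supsetneq Q}z_R.
\]
The first term has norm at most $\|Sz_Q\|_Q$. To the second we apply
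\eqref{rank}. By Lemma \ref{defect}, the sum of the squares of
$r_\ell(U_Q,3Q)$ is $\lesssim\omega(\mT)$.

For the remaining term, let $u_\mT=\sum_{R\in\mT}u_R$, and let $u_{\mT,k}$ be
the part of this sum with $\ell(R)\le3^{-k}$. On $3Q$, the function $U_Q$
differs from $u_\mT-u_{\mT,k}$ by a multiple of $u_{\hat Q}$. Hence
\[
 \sum_Q\ell(Q)^{-2}\dist_{3Q}(U_Q,E_Q)^2\lesssim
 \sum_k9^k\dist(u_\mT,\mE_k)^2+\sum_k9^k\|u_{\mT,k}\|^2.
\]
The first sum on the right is $\lesssim\|f_\mT\|^2$ by (D). By \eqref{Fried},
\begin{equation}\label{tails}
 \sum_k9^k\|u_{\mT,k}\|^2\lesssim
 \sum_k\Big(\sum_{i\ge k}3^{k-i}\omega(\mT\cap\mC_i^a)^{1/2}\Big)^2
 \lesssim\omega(\mT).
\end{equation}
This proves (H3).

The sum of all $u_Q$ is the sum of $\Pi_Qu$ over the maximal cubes. So Theorem
\ref{tree} gives $\omega(\mF)\lesssim\|Su\|^2$. Now test $\beta_Q(u)$ with
$w=\Pi_Qu$. For $\ell(Q)=3^{-k}$ we have $\Pi_Qu=1_Qu_{\mF,k}$, so
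\eqref{tails} bounds $\sum\ell(Q)^{-2}\|\Pi_Qu\|^2$.

Finally, redefine $z_R=u_{\hat R}$ if $R$ has a parent, and $z_R=u-\Pi_Ru$ if
not. Then $\sum\|Sz_R\|_R^2\lesssim\|Su\|^2$, and
$u-\Pi_Qu=z_Q+\sum_{R\supsetneq Q}z_R$ on $Q$. Lemma \ref{defect} gives
$\sum r_{\ell(Q)}(u-\Pi_Qu,Q)^2\lesssim\|Su\|^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{DK}]
The range $t>1/3$ is controlled by $\|tL(I+t^2L)^{-1}u\|\le2t^{-1}\|u\|$. In
view of Lemma \ref{beta}, it suffices to show that
\begin{equation}\label{onescale}
 \|tL(I+t^2L)^{-1}u\|\lesssim\beta:=\Big(\sum_{Q\in\mC_k}\beta_Q(u)^2\Big)^{1/2}
\end{equation}
when $\ell/3<t\le\ell=3^{-k}$ and $k\ge1$.

Let $w_Q$ be a minimiser for $\beta_Q(u)$, and put $w=\sum\chi_Qw_Q$. The series
converges in $\mV$ by \eqref{wbound}, and $\|w\|\lesssim\ell\beta$. Let
$\|g\|=1$ and $\phi=t(I+t^2L^*)^{-1}g$. Then
$\|\phi\|_\ell+\ell\|L^*\phi\|\lesssim1$, and so
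$\sum\|\chi_Q\phi\|_\ell^2\lesssim1$. We have
$(tL(I+t^2L)^{-1}u,g)=J[u,\phi]$, and
\[
 J[u,\phi]=(w,L^*\phi)+\sum_QJ[u-w_Q,\chi_Q\phi]
 +\sum_{Q,R}J[\chi_R(w_Q-w_R),\chi_Q\phi].
\]
The first two terms are $\lesssim\beta$ in modulus. In the third, each $Q$
interacts with boundedly many $R$. Apply \eqref{Cacc} on $G=Q\cap R$, with a
function $\chi$ equal to $\chi_R$ on $\frac12Q$. Since
$w_Q-w_R=(u-w_R)-(u-w_Q)$, we get
\[
 \|S(\chi_R(w_Q-w_R))\|_{\frac12Q}\lesssim\beta_Q(u)+\beta_R(u).
\]
So the third term is also $\lesssim\beta$, and \eqref{onescale} follows.
\end{proof}

\section{Proof of Theorem \ref{tree}}\label{proof}

We may delete the nodes with $f_Q=0$. By (H1) we may also assume that $\mF$ has
a largest element. A \emph{subtree} is a set $\mT\subset\mF$ which has a largest
element, its \emph{top}, and which contains every node lying between two of its
nodes. Put
\[
 \rho(\mT)=\|f_\mT\|^2/\omega(\mT).
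\]
This is positive by (H2), and we must bound $\rho(\mF)$ from below.

We shall cut $\mF$ into subtrees, one cut at a time, until $\rho$ is bounded
below on every piece. A cut can increase $\sum\omega(\mT)\log\rho(\mT)$ only
through the inner product of the two parts. We charge the increase to the nodes
above the cut, and use (H3) to show that the total charge on a node $Q$ is
$\lesssim\omega_Q$.

\subsection{Layers}

Sets $\mL_1,\dots,\mL_M\subset\mF$ are \emph{layers} if, for $j<i$, no element
of $\mL_j$ is below or equal to an element of $\mL_i$. The following lemma is the
Hilbert space case of estimates of Gurarii--Gurarii and James \cite{GG,Jam}.

\begin{lem}\label{layers}
There is $\gamma\in(0,1)$, depending only on $C_0$, with the following property.
Let $\mL_1,\dots,\mL_M$ be layers, let $p_i$ be the orthogonal projection onto
the span of $\{f_Q:Q\in\mL_i\}$, and let $z_i=p_iz_i$. Then, for $x\in\mH$,
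\[
 \sum\|p_ix\|^2\lesssim M^\gamma\|x\|^2,\qquad
 \sum\|z_i\|^2\lesssim M^\gamma\Big\|\sum z_i\Big\|^2.
\]
\end{lem}

\begin{proof}
Omit the $z_i$ which are zero. By (H2) the others are independent, and on their
span the projections onto tails have norm at most $C_0$. If $z$ and $z'$ are the
sums over two consecutive blocks, then $\|z'\|\le C_0\|\lambda z+z'\|$ for all
$\lambda$. So $|(z,z')|\le(1-C_0^{-2})^{1/2}\|z\|\|z'\|$. Define $\gamma$ by
$2^\gamma=1+(1-C_0^{-2})^{1/2}$. Repeated bisection gives
\begin{equation}\label{upper}
 \Big\|\sum z_i\Big\|^2\le2M^\gamma\sum\|z_i\|^2,
\end{equation}
and the first estimate is the dual of this.

The dual basis $(z_i^*)$ in the span of the $z_i$ has the same bound for its tail
projections, and $\|z_i\|\|z_i^*\|\le2C_0$. Write
$\sum\|z_i\|^2=(\sum z_i,\sum\|z_i\|^2z_i^*)$, and apply \eqref{upper} to the
vectors $\|z_i\|^2z_i^*$. This gives the second estimate.
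\end{proof}

\subsection{Good nodes}

Fix a subtree $\mT$ with $\rho=\rho(\mT)\le1$, and write $f=f_\mT$ and
$\omega=\omega(\mT)$. In this subsection and the next, all nodes belong to $\mT$.
Let $\mT_Q=\{R\in\mT:R\le Q\}$, and put
\begin{gather*}
 x_Q=x_Q^\mT,\qquad y_Q=f_{\mT_Q},\qquad W_Q=\omega(\mT_Q),\\
 h_Q=\frac{\omega_Q}{W_Q},\qquad \delta_Q=\frac{|(x_Q,y_Q)|}{\rho W_Q}.
\end{gather*}

We introduce a time variable for which $\omega$ is uniformly distributed. Set
\[
 t_Q=\prod_{R>Q}(1-h_R),\qquad I_Q=\big(t_Q(1-h_Q),t_Q\big],\qquad
 \nu_Q=W_Q/t_Q.
\]
Along each maximal chain the intervals $I_Q$ partition $(0,1]$, with lower nodes
at smaller times. Moreover $\omega_Q=\nu_Q|I_Q|$, and if $Q$ has children, then
$\nu_Q$ is the sum of their $\nu_R$. Thus $\mA_t=\{Q:t\in I_Q\}$ is an antichain.
Writing $\nu(\mB)=\sum_{Q\in\mB}\nu_Q$, we have
\begin{equation}\label{time}
 \nu(\mA_t)=\omega,\qquad
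 \omega(\mB)=\int_0^1\nu(\mB\cap\mA_t)\,dt\quad\text{for }\mB\subset\mT.
\end{equation}
By (H1), $x_Q=P_Qf-y_Q$, and the projections $P_Q$, $Q\in\mA_t$, are mutually
orthogonal. Together with (H2), this gives
\begin{equation}\label{slice}
 \sum_{Q\in\mA_t}\big(\|x_Q\|^2+\|y_Q\|^2\big)\lesssim\|f\|^2=\rho\omega.
\end{equation}

\begin{lem}\label{good}
There are $\alpha>0$ and $\Lambda\ge1$, depending only on $C_0$, such that the
nodes $Q$ with the following properties have total weight at least $\omega/2$.
\begin{itemize}
\item[(a)] $\|x_Q\|^2+\|y_Q\|^2\le\Lambda\rho W_Q$ and $h_Q\le\Lambda\rho$.
\item[(b)] $\dist(x_Q,F_Q)^2\le\Lambda h_Q^\alpha\rho W_Q$.
\item[(c)] For every subtree $\mS\subset\mT$ with top $Q$,
\[
 |(x_Q,f_\mS)|^2\le\Lambda\big(\omega(\mS)/W_Q\big)^\alpha\rho W_Q\|f_\mS\|^2.
\]
\end{itemize}
\end{lem}

We call these nodes \emph{good in} $\mT$.

\begin{proof}
For an integer $M\ge1$ and $\vartheta\in(0,1]$, let $s_i=(M-i+\vartheta)/M$ for
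$1\le i\le M$, and let $s_{M+1}=0$. Let $X_i$ be the sum of the $f_R$ with
$\inf I_R\ge s_i$. The differences $X_{i+1}-X_i$ are sums over layers, and
$\|X_i\|\lesssim\|f\|$ by (H2). Also $P_QX_i=x_Q$ for $Q\in\mA_{s_i}$.

\emph{Long intervals.} Suppose that $|I_Q|\ge1/M$, and let $i$ be the largest
index with $s_i\in I_Q$. Then $Q$ is a maximal element of the layer which defines
$X_{i+1}-X_i$. By (H1), (H2) and Lemma \ref{layers}, such nodes have total weight
$\lesssim\sum_i\|X_{i+1}-X_i\|^2\lesssim M^\gamma\rho\omega$. Hence
\begin{equation}\label{long}
 \omega\{Q:|I_Q|\ge\epsilon\}\lesssim\epsilon^{-\gamma}\rho\omega,\qquad\epsilon>0.
\end{equation}

\emph{Small subtrees.} Let $\eta=(1-\gamma)/2$, and let $k\ge1$ be an integer.
Call $Q$ \emph{$k$-bad} if there is a subtree $\mS_Q\subset\mT$ with top $Q$ such
that
\[
 \omega(\mS_Q)\le k^{-5}\nu_Q,\qquad
 |(x_Q,f_{\mS_Q})|^2>k^{-\eta}\rho\nu_Q\|f_{\mS_Q}\|^2.
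\]
Fix one such $\mS_Q$ for each $k$-bad $Q$. We claim that
\begin{equation}\label{bad}
 \omega\{Q:Q\text{ is $k$-bad}\}\lesssim k^{-\eta}\omega.
\end{equation}
Take $M=k^2$, and let $\mB_i$ be the set of $k$-bad nodes in $\mA_{s_i}$. By
\eqref{time} and integration in $\vartheta$, it suffices to prove that
$M^{-1}\sum_i\nu(\mB_i)\lesssim k^{-\eta}\omega$.

Let $j<i$ and $Q\in\mB_j$. For $s_i\le t\le s_j$, each node of
$\mS_Q\cap\mA_{s_i}$ is below or equal to a node of $\mS_Q\cap\mA_t$. So
$\nu(\mS_Q\cap\mA_{s_i})\le\nu(\mS_Q\cap\mA_t)$. Integration in $t$ gives
\[
 \nu(\mS_Q\cap\mA_{s_i})\le M\omega(\mS_Q)\le k^{-3}\nu_Q.
\]
Let $\mB_i'$ consist of the nodes of $\mB_i$ which lie in no $\mS_Q$ with
$Q\in\mB_j$ and $j<i$. Summing over $Q$ and $j$, we obtain
$\nu(\mB_i\setminus\mB_i')\le\omega/k$.

The sets $\mL_i=\bigcup_{Q\in\mB_i'}\mS_Q$ are layers. Indeed, suppose that
$j<i$, $Q\in\mB_j'$, $R\in\mB_i'$, and that $R'\le R$ for some $R'\in\mS_Q$. Then
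$Q$ and $R$ are comparable, and $R\le Q$ because $s_i<s_j$. So $R\in\mS_Q$,
contrary to the definition of $\mB_i'$.

Let $p_i$ be the projections for these layers. The vectors $f_{\mS_Q}$,
$Q\in\mB_i'$, are orthogonal, so Bessel's inequality gives
\[
 k^{-\eta}\rho\,\nu(\mB_i')\le\|p_iX_i\|^2.
\]
Divide the indices into $k$ blocks $i_l\le i<i_{l+1}$ of length $k$. Within a
block, $\|X_i-X_{i_l}\|\lesssim\|X_{i_{l+1}}-X_{i_l}\|$ by (H2). The two
estimates of Lemma \ref{layers} now give
\[
 \sum_i\|p_iX_i\|^2\lesssim
 \sum_{l=1}^k\big(k^\gamma\|X_{i_l}\|^2+k\|X_{i_{l+1}}-X_{i_l}\|^2\big)
 \lesssim k^{1+\gamma}\rho\omega.
\]
Hence $M^{-1}\sum_i\nu(\mB_i')\lesssim k^{\eta+\gamma-1}\omega=k^{-\eta}\omega$.
This proves \eqref{bad}.

\emph{Conclusion.} If $C$ and $j_0$ are large enough, each of the following
conditions defines a set of nodes of weight at most $\omega/10$:
\begin{itemize}
\item $t_Q\le1/10$, by \eqref{time};
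\item $\|x_Q\|^2+\|y_Q\|^2>C\rho\nu_Q$, by \eqref{time} and \eqref{slice};
\item $\dist(x_Q,F_Q)^2>C\omega_Q$, by (H3) and $\rho\le1$;
\item $|I_Q|^\gamma>C\rho$, by \eqref{long};
\item $Q$ is $2^j$-bad for some $j\ge j_0$, by \eqref{bad}.
\end{itemize}
Let $Q$ satisfy none of them, and put $\alpha=\eta/5$. Then
$W_Q\le\nu_Q\le10W_Q$ and $h_Q\le h_Q^\gamma\lesssim\rho$. This gives (a). It
also gives (b), since $\omega_Q=h_QW_Q\lesssim h_Q^{1-\gamma}\rho W_Q$.

For (c), let $j\ge0$ be the largest integer with $\omega(\mS)\le2^{-5j}W_Q$. If
$j\ge j_0$, use that $Q$ is not $2^j$-bad. If $j<j_0$, use the bound for
$\|x_Q\|$.
\end{proof}

\subsection{The choice of a cut}

Put $\rho_0=1/(2\Lambda)$.

\begin{lem}\label{cut}
If $\rho\le\rho_0$, then there is a node $Q$, other than the top of $\mT$, such
that
\begin{equation}\label{charge}
 \delta_QW_Q\lesssim\sum_{R>Q,\ R\text{ good}}
 \omega_R\,\frac{W_Q}{W_R}\,\big(\delta_R^{1/2}+h_R\big).
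\end{equation}
\end{lem}

\begin{proof}
Let $\epsilon_Q$ be the sum of $h_R$ over the good nodes $R>Q$. Good nodes have
$h_R\le1/2$, so
\[
 \sum_Q\omega_Q\epsilon_Q=\sum_{R\text{ good}}h_R(W_R-\omega_R)
 =\sum_{R\text{ good}}\omega_R(1-h_R)\ge\omega/4.
\]
For $Q\in\mA_t$ we have $W_Q\ge t\nu_Q$. Thus \eqref{slice} gives
$\sum_{Q\in\mA_t}\nu_Q\delta_Q\lesssim\omega/t$. By the Cauchy--Schwarz
inequality,
\[
 \sum_Q\omega_Q\delta_Q^{1/2}=\int_0^1\sum_{Q\in\mA_t}\nu_Q\delta_Q^{1/2}\,dt
 \lesssim\omega\int_0^1t^{-1/2}\,dt\lesssim\omega.
\]
It follows that $\lambda=\min\{\delta_Q^{1/2}/\epsilon_Q:\epsilon_Q>0\}$
satisfies $\lambda\lesssim1$. Let $Q$ attain the minimum. It is not the top,
since $\epsilon_Q>0$. As $\lambda\epsilon_R\le\delta_R^{1/2}$ for every $R$,
\[
 \delta_Q=\lambda^2\epsilon_Q^2
 =\lambda^2\sum_{R>Q,\ R\text{ good}}h_R(2\epsilon_R+h_R)
 \lesssim\sum_{R>Q,\ R\text{ good}}h_R(\delta_R^{1/2}+h_R).
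\]
Multiplication by $W_Q$ gives \eqref{charge}.
\end{proof}

\subsection{Summing the charges}

Start with the partition $\{\mF\}$. As long as some piece $\mT$ has
$\rho(\mT)\le\rho_0$, choose $Q$ by Lemma \ref{cut}, and replace $\mT$ by the two
subtrees $\mT'=\mT\setminus\mT_Q$ and $\mT''=\mT_Q$. The process stops because
$\mF$ is finite.

By (H1) we have $(f_{\mT'},f_{\mT''})=(x_Q,y_Q)$. Hence
\[
 \|f_{\mT'}\|^2+\|f_{\mT''}\|^2\le\rho(\mT)\big(\omega(\mT)+2\delta_QW_Q\big).
\]
By concavity of the logarithm,
\[
 \omega(\mT')\log\rho(\mT')+\omega(\mT'')\log\rho(\mT'')
 \le\omega(\mT)\log\rho(\mT)+2\delta_QW_Q.
\]
All the final pieces have $\rho>\rho_0$, so
\[
 \omega(\mF)\log\rho_0\le\omega(\mF)\log\rho(\mF)+2\sum_{\text{cuts}}\delta_QW_Q.
\]
It remains to prove that the last sum is $\lesssim\omega(\mF)$.

Fix $R\in\mF$. Let $\mT_1\supset\mT_2\supset\cdots$ be the successive pieces for
whose cut $R$ occurs on the right of \eqref{charge}. In particular $R$ is good in
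each $\mT_j$. Write $\rho_j=\rho(\mT_j)$, and write
$x_j,y_j,W_j,h_j,\delta_j$ for the quantities attached to $R$ in $\mT_j$. Let
$d_j$ be the weight which the cut removes from below $R$. Then
$W_{j+1}\le W_j-d_j$ and $W_j-d_j\ge\omega_R$. By \eqref{charge}, the following
lemma is all that we need.

\begin{lem}
We have $\sum_j(d_j/W_j)(\delta_j^{1/2}+h_j)\lesssim1$.
\end{lem}

\begin{proof}
The intervals $(W_j-d_j,W_j]$ are disjoint. Therefore
\[
 \sum_j\frac{d_j}{W_j}h_j=\omega_R\sum_j\frac{d_j}{W_j^2}
 \le\omega_R\int_{\omega_R}^\infty\frac{dW}{W^2}=1.
\]

Let $0<\delta\le1$, and put $\tau=\delta/(8N\Lambda)$ and
$\sigma=\tau^{4/\alpha}$. We claim that there are no indices
$j_1<\dots<j_{2N+1}$ such that all $\delta_{j_i}\ge\delta$ and all
$W_{j_{i+1}}\le\sigma W_{j_i}$. Suppose that there are. For $1\le i,k\le2N$, set
\[
 \xi_i=\frac{x_{j_i}}{(\rho_{j_i}W_{j_i})^{1/2}},\qquad
 \zeta_k=\frac{y_{j_k}}{(\rho_{j_k}W_{j_k})^{1/2}},\qquad
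 \Gamma_{ik}=(\xi_i,\zeta_k).
\]
We estimate $\det\Gamma$ in two ways.

First, $|\Gamma_{ii}|\ge\delta$. By Lemma \ref{good}(a), the vectors $\xi_i$ and
$\zeta_k$ have norm at most $\Lambda^{1/2}$, so $|\Gamma_{ik}|\le\Lambda$. For
$k>i$, the vector $y_{j_k}$ is the sum over a subtree of $\mT_{j_i}$ with top $R$
and weight at most $\sigma^{k-i}W_{j_i}$. So (c) gives
$|\Gamma_{ik}|\le\Lambda\tau^{2(k-i)}$. The matrix $(\tau^{i-k}\Gamma_{ik})$ is
similar to $\Gamma$, and its off-diagonal entries are at most
$\Lambda\tau^{|i-k|}$ in modulus. Its off-diagonal part thus has norm at most
$4\Lambda\tau\le\delta/2$. Consequently
\[
 |\det\Gamma|\ge(\delta/2)^{2N}.
\]

Second, $h_{j_i}\le W_{j_{2N+1}}/W_{j_i}\le\sigma$ for $i\le2N$. By (b), every
$\xi_i$ lies within $\Lambda^{1/2}\tau^2$ of the same space $F_R$. So $\Gamma$ is
within $2N\Lambda\tau^2$ of a matrix of rank at most $N$, and
$\|\Gamma\|\le2N\Lambda$. Multiplying the singular values, we get
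\[
 |\det\Gamma|\le(2N\Lambda)^N(2N\Lambda\tau^2)^N=(\delta/4)^{2N}.
\]
This contradiction proves the claim.

By the claim and a greedy selection, the numbers $W_j$ with $\delta_j\ge\delta$
are covered by $2N$ intervals of the form $(\sigma W,W]$. Now
$d_j/W_j\le1$ always, and $d_j/W_j\le\log(W_j/W_{j+1})$ unless $j$ is the last
index. So the indices with $W_j$ in one such interval contribute at most
$1+\log(1/\sigma)$ to $\sum d_j/W_j$. Thus
\[
 \sum_{\delta_j\ge\delta}\frac{d_j}{W_j}\lesssim\log\frac2\delta.
\]
Finally $\delta_j\le\Lambda$ by (a). Taking $\delta=2^{-l}$ and summing, we
obtain
\[
 \sum_j\frac{d_j}{W_j}\delta_j^{1/2}\lesssim\sum_{l\ge0}2^{-l/2}(l+1)\lesssim1.
 \qedhere
\]
\end{proof}

We conclude that $\log\rho(\mF)\ge\log\rho_0-C$, with $C$ depending only on $C_0$
and $N$. Theorem \ref{tree} is proved, and with it Theorems \ref{systems} and
\ref{main}.

\end{document}
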